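# The Lieb–Yngvason conjecture for Bose gases with attractive interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lieb and Yngvason conjectured in 1998 that the dilute Bose gas has energy density $4\pi a\rho^2(1+o(1))$ whenever the scattering length $a$ is positive and there is no many-body bound state of negative energy. We prove this for attractive wells of every depth strictly below the binding threshold, allowing hard cores and van der Waals tails. For bounded potentials of finite range we also prove the Lee–Huang–Yang formula. At the threshold itself the conjecture is false: we construct a potential with $a=3$ and no bound state of negative or zero energy whose energy density vanishes identically.

## 1. Results

Let $v:\mathbb R^3\to(-\infty,\infty]$ be radial, measurable and bounded below, with $|v(x)|\le C|x|^{-3-\gamma}$ for large $|x|$ and some $\gamma>0$. Write $v=v_+-v_-$ and

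$$H_N=T+V,\qquad T=-\sum_i\Delta_i,\qquad V=\sum_{i<j}v(x_i-x_j).$$

We regard $H_N$ as a quadratic form $H_N[\Phi]$ on $H^1$ functions of finite potential energy.

Let $E_N$ be its ground state energy on the torus $\Lambda$ of side $L$, where $v$ is evaluated at the torus distance. Put $\rho=N/L^3$. We write $e(\rho)$ for any limit point of $E_N/L^3$ in the thermodynamic limit. The scattering length is defined by

$$8\pi a=\inf\Big\{\int 2|\nabla f|^2+vf^2:\ f-1\in\dot H^1(\mathbb R^3)\Big\}.\tag{1}$$

Call $v$ **non-binding** if $H_N\ge0$ on $\mathbb R^{3N}$ for every $N$.

### Previous results

For $v\ge0$, the formula $e(\rho)\sim4\pi a\rho^2$ is due to Dyson [1] (upper bound) and Lieb and Yngvason [2] (lower bound). The Lee–Huang–Yang correction was proved as a lower bound by Fournais and Solovej [3]. The upper bound is due to Yau and Yin [4], Basti, Cenatiempo and Schlein [5] and, with hard cores, Basti, Brooks, Cenatiempo, Olgiati and Schlein [6]. Condensation in the Gross–Pitaevskii limit is due to Lieb and Seiringer [7]. All of these results assume $v\ge0$.

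Real atoms attract each other. Lieb and Yngvason [2] conjectured that the leading-order formula "requires only a positive scattering length *and* the absence of any many-body, negative energy bound state".

Lee [8] proved the lower bound for a sufficiently small negative part. Yin [9] proved the upper bound for finite-range potentials with $a>0$. He also proved the lower bound, with relative error $\rho^{1/17}$, when the negative part is sufficiently shallow or narrow compared with a repulsive core. To my knowledge these are the best results on the conjecture, and no second-order formula is known for a potential that changes sign.

### New results

Let $W_r$ be the number of pairs with $|x_i-x_j|\le r$, and let $W=W_1$. Call $v$ **strictly non-binding** if $(1+\varepsilon)v-\varepsilon1_{\{|x|\le1\}}$ is non-binding for some $\varepsilon>0$. Equivalently, for some $c_0\in(0,1)$,

$$H_N\ge c_0(T+W)\quad\text{on }\mathbb R^{3N}\text{ for all }N.\tag{2}$$

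**Theorem 1.** Let $v$ be strictly non-binding, with $a>0$.

(a) If $v$ has finite range, then for small $\rho$ and all $N\ge L$,
$$|E_N/L^3-4\pi a\rho^2|\le C\rho^{2+1/15}.$$
In every ground state, the fraction of particles outside the constant orbital is at most $C\rho^{16/15}L^2$. In particular, there is complete condensation in the Gross–Pitaevskii limit $L=N\to\infty$.

(b) Without the finite-range assumption, $e(\rho)=4\pi a\rho^2(1+o(1))$ as $\rho\to0$.

**Theorem 2.** Let $v$ be strictly non-binding, bounded and of finite range, with $a>0$. Then, for some $\eta>0$,
$$e(\rho)=4\pi a\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho a^3}\Big)+O(\rho^{5/2+\eta}).$$

**Theorem 3.** There is a finite-range potential with $a=3$ such that $H_N\ge c_NT$ with $c_N>0$ for every $N$, but $e(\rho)=0$ for every $\rho>0$.

**Corollary 4.** Suppose that $v\ge\delta$ on $\{|x|\le\delta\}$ for some $\delta>0$. There is $\lambda_c\in(0,\infty]$ such that $v_+-\lambda v_-$, for $\lambda\ge0$, is non-binding exactly when $\lambda\le\lambda_c$. The Lieb–Yngvason conjecture holds for every $\lambda<\lambda_c$. It can fail at $\lambda=\lambda_c$.

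Thus in each such family the conjecture is true with at most one exception, and the exception can occur. The counterexample has a hard shell. We do not classify the potentials that lie exactly at the threshold.

### Method

The main idea comes from the work of Frank, Lemm and Simon [10] on fermion pairs in a domain. Following Davies [11], they combine a Hardy inequality with the Euler–Lagrange equation to show that a minimizer has little mass near the boundary, with a power gain set by the Hardy constant. They also extend wave functions by zero, so that whole-space spectral information applies inside a container.

We use both devices in configuration space, with the collision sets in place of the boundary. Extending a local cluster by zero turns (2) into a Hardy inequality for $H_N-E_N$ (Section 3). Davies' argument then shows that $k$-particle densities are at most $\rho^{k-\varepsilon}$ (Section 4). This reduces the energy to a two-body problem, where the sign of $v$ no longer matters (Sections 5 and 6).

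## 2. Preliminaries

In Sections 2–6, $v$ satisfies (2), has $a>0$, and vanishes for $|x|>R_0$, where $R_0\ge1$. The density is small and $N\ge L$, that is, $L\ge\rho^{-1/2}$. Constants do not depend on $N$ or $L$.

We write $B_r$ for the ball of radius $r$ about $0$, and $n_A$ for the number of particles in $A$. We also set $\nu_i(r)=\#\{j\ne i:|x_j-x_i|\le r\}$ and $\langle F\rangle_\Phi=\int F|\Phi|^2$.

**Ground states.** No symmetry need be imposed on trial functions. Let $\Psi_0$ be any normalized minimizer. Average $|\Psi_0|^2$ over permutations and simultaneous translations, and let $\Psi$ be the square root of the result.

Pointwise, $|\nabla_i\Psi|^2$ is at most the corresponding average of squared gradients, and the potential energy is unchanged. Hence $\Psi$ is a symmetric, translation-invariant minimizer, and equality holds almost everywhere. We write $\langle\cdot\rangle=\langle\cdot\rangle_\Psi$. For real Lipschitz $F$, the Euler–Lagrange equation gives

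$$(H_N-E_N)[F\Psi]=\langle|\nabla F|^2\rangle.\tag{3}$$

**Scattering.** By (2) with $N=2$, the form $\int2|\nabla u|^2+vu^2$ is coercive on $\dot H^1$. So (1) has a unique minimizer $f$, which is radial and nonnegative. It equals $1-a/|x|$ for $|x|\ge R_0$, so $a\le R_0$. It is bounded, because $-2\Delta f\le v_-f$.

For $b>R_0$ and radial $m\in H^1(B_b)$,

$$\int_{B_b}|\nabla m|^2+\tfrac12vm^2\ \ge\ \frac{4\pi a}{1-a/b}\,m(b)^2,\tag{4}$$

with equality for $m=f$. To see this, extend $m$ by a multiple of $1-a/|x|$ and use (1).

**Counting pairs.** Define the measure
$$G_\Phi(A)=\sum_i\int1_A(x_i)\Big(|\nabla_i\Phi|^2+\tfrac12\nu_i(1)|\Phi|^2\Big).$$
Its total mass is $(T+W)[\Phi]$.

**Lemma 5.** For every cube $Q$ of side $\ell\ge1$, in $\mathbb R^3$ or in $\Lambda$, we have $\langle n_Q(n_Q-1)\rangle_\Phi\le C\ell^3G_\Phi(Q)$.

*Proof.* Fix which particles lie in $Q$, and fix the positions of the others. It suffices to show that the Neumann form $T+W$ on $Q^n$ is at least $cn(n-1)\ell^{-3}$.

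For any cube of side $\ell\ge\frac12$ and any $y\in Q$, the inequality $\|u-\bar u\|_6\le C\|\nabla u\|_2$ gives
$$\int_Qu^2\le C\ell^3\Big(\int_Q|\nabla u|^2+\int_{Q\cap B(y,1)}u^2\Big).$$
Grouping the particles into disjoint pairs, we obtain $T+W\ge c(n-1)\ell^{-3}$.

Now let $n\ge2$ and $m=\lfloor(n/2)^{1/3}\rfloor$. If $m\le2\ell$, divide $Q$ into $m^3$ cubes and use this bound in each. We get $T+W\ge c(n-m^3)(m/\ell)^3\ge c'n^2\ell^{-3}$.

If $m>2\ell$, divide $Q$ into $M=\lceil2\ell\rceil^3\le n/2$ cubes. Each has diameter less than $1$, so $W\ge\frac12(n^2/M-n)\ge cn^2\ell^{-3}$. ∎

Let $A^{+s}$ be the $s$-neighbourhood of $A$. Integrate Lemma 5 over the cubes of side $4r$ centred in $A^{+r}$. For $1\le r\le L/4$ this gives

$$\Big\langle\sum_i1_A(x_i)\nu_i(r)\Big\rangle_\Phi\le Cr^3G_\Phi(A^{+5r}),\qquad W_r\le Cr^3(T+W).\tag{5}$$

The second inequality holds for all $r\ge1$, both in $\mathbb R^3$ and in $\Lambda$. For $r>L/4$, take $Q=\Lambda$.

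**Adding a particle.** The next lemma uses a variant of Dyson's trial function [1].

**Lemma 6.** For $0\le n<N$ we have $E_{n+1}\le E_n+C\rho$. Moreover, $E_N\le4\pi a\rho^2L^3(1+C\rho^{1/4})$.

*Proof.* Let $b=\rho^{-1/4}$. For $r\le b$ put
$$f_b(r)=\frac{f(r)}{1-a/b},\qquad h(r)=\frac{(1-R_0/r)_+}{1-R_0/b},$$
and let both functions equal $1$ for $r>b$.

Given $X=(x_1,\dots,x_n)$, let $t_j$ be the distance from $x_j$ to its nearest neighbour, and let $\theta_j=\min\{1,(t_j/b-2)_+\}$. Define
$$F(x;X)=h(\operatorname{dist}(x,X))+\sum_j\theta_j\,(f_b-h)(|x-x_j|).$$
On the Voronoi cell of $x_j$ this equals $((1-\theta_j)h+\theta_jf_b)(|x-x_j|)$. It vanishes at those points of the cell that are within $R_0$ of another $x_k$. In particular $F$ is bounded, and $Z(X)=\int F^2dx\ge L^3(1-C\rho b^3)$.

Consider
$$J(X)=\int\Big(|\nabla_xF|^2+|\nabla_XF|^2+\sum_jv(x-x_j)F^2\Big)dx.$$
By (4), a cell with $t_j>3b$ contributes $8\pi a/(1-a/b)$. Any other cell contributes at most $C$, since $|\nabla\theta_j|^2\le2b^{-2}$ and $\int|f_b-h|^2\le Cb$. Thus
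$$J\le8\pi an(1+C/b)+C\,\#\{j:t_j\le3b\}.$$

For normalized $\Phi(X)$, put $\Phi'=\Phi u$ with $u=F/\sqrt Z$. Since $\int u^2dx=1$, we have $\int u\nabla_Xu\,dx=0$ and $\int|\nabla_Xu|^2dx\le Z^{-1}\int|\nabla_XF|^2dx$. Therefore
$$H_{n+1}[\Phi']\le H_n[\Phi]+\langle J/Z\rangle_\Phi.$$
As $J\le Cn$, the first claim follows.

For the second claim, iterate the construction starting from $n=0$. Each new particle has conditional density at most $CL^{-3}$. Hence the expectation of $\#\{j:t_j\le3b\}$ is at most $Cn\rho b^3$. Now sum over $n<N$. ∎

## 3. A Hardy inequality above the ground state

**Proposition 7.** There are an absolute constant $c_*>0$ and constants $R_*,C$ depending on $v$ such that, for $R_*\le R\le L/10$ and all $\Phi$,
$$(H_N-E_N)[\Phi]+C(R^{-1}+\rho^2R^3)\|\Phi\|^2\ \ge\ c_*c_0\int_\Lambda e^{-|x|/R}\,G_\Phi(dx).$$

*Proof.* Fix $\tau\in(0,1)$ and $z\in\Lambda$. Choose $\chi^2+\tilde\chi^2=1$ with $\chi=1$ on $B(z,R)$, $\chi=0$ outside $B(z,(1+\tau)R)$, and $|\nabla\chi|^2+|\nabla\tilde\chi|^2\le C(\tau R)^{-2}$. For $I\subset\{1,\dots,N\}$ put
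$$\Phi_I=\Phi\prod_{i\in I}\chi(x_i)\prod_{i\notin I}\tilde\chi(x_i).$$
Then $\sum_I|\Phi_I|^2=|\Phi|^2$. Let $Q_z$ be the cube of side $4R$ centred at $z$. The IMS formula gives
$$H_N[\Phi]\ge\sum_IH_N[\Phi_I]-C(\tau R)^{-2}\langle n_{Q_z}\rangle_\Phi.$$
We split $H_N[\Phi_I]$ into three parts.

* *The particles in $I$.* They lie in a ball on which torus and Euclidean distances agree. Extend by zero to $\mathbb R^{3|I|}$ and apply (2). A particle in $B(z,R)$ always belongs to $I$, so the sum over $I$ is at least $c_0G_\Phi(B(z,R-1))$.
* *The other particles.* By Lemma 6, their energy is at least $E_{N-|I|}\ge E_N-C\rho|I|$. On the support of $\Phi_I$ we have $|I|\le n_{Q_z}$.
* *The interaction between the two groups.* It involves only those $i\in I$ with $|x_i-z|\ge R-R_0$. By (5), its sum over $I$ is at least $-CG_\Phi(\Sigma_z)$, where $\Sigma_z=\{x:\big||x-z|-R\big|\le\tau R+6R_0\}$.

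For integers $n\ge0$ and $\beta,\delta>0$,
$$\beta n\le\delta n(n-1)+\beta+\beta^2/\delta.\tag{6}$$
Use this with $\beta=C(\rho+(\tau R)^{-2})$ and $\delta=\tau R^{-3}$, and apply Lemma 5. We obtain
$$(H_N-E_N)[\Phi]+C_\tau(R^{-1}+\rho^2R^3)\|\Phi\|^2\ge c_0G_\Phi(B(z,R-1))-CG_\Phi(\Sigma_z)-C\tau G_\Phi(Q_z).$$

Average over $z$ with probability density proportional to $e^{-|z|/R}$. For $|x-z|\le4R$, this density is comparable to $R^{-3}e^{-|x|/R}$. Also $|\Sigma_z|\le C(\tau R+R_0)R^2$. So the averaged right side is at least
$$\big(2c_*c_0-C\tau-CR_0/R\big)\int e^{-|x|/R}G_\Phi(dx),$$
with $c_*$ absolute. Choose $\tau$ small and then $R_*$ large. ∎

From now until Section 7, set $R=\rho^{-1/2}/10$. Then $R^{-1}+\rho^2R^3\le C\sqrt\rho$. Since $G_\Psi$ is a multiple of Lebesgue measure, Proposition 7 gives

$$(T+W)[\Psi]\le C\rho^2L^3.\tag{7}$$

Let $U>0$ be superharmonic and locally Lipschitz on $\mathbb R^3$. Testing $-\Delta U\ge0$ with $u^2/U$ gives the Hardy inequality $\int|\nabla\log U|^2u^2\le4\int|\nabla u|^2$. The same inequality holds for $U=|x-z|^{-1}$.

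Apply it in each variable $x_i$, after a cutoff between $B_R$ and $B_{2R}$. The cutoff error is $CR^{-2}n_{B_{2R}}$, which we bound using (6) with $\delta=R^{-3}$ and Lemma 5. Proposition 7 then yields

$$\Big\langle\sum_i1_{B_R}(x_i)|\nabla\log U(x_i)|^2\Big\rangle_\Phi\le C_H\Big((H_N-E_N)[\Phi]+\sqrt\rho\,\|\Phi\|^2\Big).\tag{8}$$

The constant $C_H$ does not depend on $U$. Put $\kappa_0=(2C_H)^{-1/2}$.

**Lemma 8.** Let $z_1,\dots,z_k\in B_{R/2}$, $1\le b\le s\le R/(2k)$ and $0<\kappa\le\kappa_0$. Let $n$ be the number of particles in $\bigcup_jB(z_j,b)$, and put $M=4C_Hk^3s^2\sqrt\rho$. Then
$$\big\langle(s/b)^{2\kappa n}\big\rangle\le2(ks/b)^{2\kappa M}.$$

*Proof.* Define
$$U(x)=\sum_j\frac1{\max\{|x-z_j|,b\}},\qquad F=\prod_i\max\{1,sU(x_i)\}^\kappa,$$
and let $\Omega=\bigcup_jB(z_j,ks)\subset B_R$. Then
$$(s/b)^{2\kappa n}\le F^2\le(ks/b)^{2\kappa n_\Omega}.$$

Let $X=(H_N-E_N)[F\Psi]$. By (3) and (8), $X\le\kappa^2C_H(X+\sqrt\rho\langle F^2\rangle)$. Hence $X\le\sqrt\rho\langle F^2\rangle$.

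Apply (8) again, now with $U=|x-z_j|^{-1}$, and sum over $j$. This gives $\langle F^2n_\Omega\rangle\le\frac M2\langle F^2\rangle$. By Markov's inequality,
$$\langle F^2\rangle\le2\langle F^21_{\{n_\Omega\le M\}}\rangle\le2(ks/b)^{2\kappa M}.\qquad∎$$

Take $k=1$, $s=2b$ and $\kappa=\kappa_0/(1+M)$. We obtain, for every integer $p\ge1$,

$$\langle n_{B_b}^p\rangle\le C_p(1+b^2\sqrt\rho)^p,\qquad1\le b\le R/4.\tag{9}$$

## 4. Correlation functions

For $x=(x_1,\dots,x_k)$, define
$$w_k(x)=\frac{N!}{(N-k)!}\int\Psi^2,\qquad K_k(x)=\frac{N!}{(N-k)!}\int\sum_{i\le k}|\nabla_i\Psi|^2,$$
where the integrals are over $x_{k+1},\dots,x_N$.

For $0<\alpha<\frac12$, let $S_k(\alpha)$ be the supremum of the averages of $w_k$ over unit balls in $\mathbb R^{3k}$ whose centre satisfies $\max_i|x_i|\le\rho^{-\alpha}$.

We write $X\lesssim Y$ if, for every $\varepsilon>0$, we have $X\le C_\varepsilon\rho^{-\varepsilon}Y$ for all sufficiently small $\rho$.

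**Proposition 9.** For every $k\ge1$ and $0<\alpha<\frac12$, we have $S_k(\alpha)\lesssim\rho^k$.

*Proof.* Constants, and the required smallness of $\rho$, may depend on $k$ and on the exponents chosen below.

**Step 1: a first bound.** Use Lemma 8 with $b=1$, $s=\rho^{-1/5}$ and $\kappa=\kappa_0$. Then $M\log(ks)\to0$, so $\langle s^{2\kappa_0n}\rangle\le3$. The number of ordered $k$-tuples of distinct particles in the union of the $k$ balls is at most
$$n^k1_{\{n\ge k\}}\le C_ks^{2\kappa_0(n-k)}.$$
Hence
$$S_k(\alpha)\le C\rho^{\beta k}\quad\text{for all }k\text{ and }\alpha,\tag{10}$$
with $\beta=2\kappa_0/5$. This exponent does not depend on $k$.

**Step 2: two differential inequalities.** Put
$$\mathcal E_k(x)=\rho\,w_k(x)+\sum_{i\le k}\int_{|y-x_i|\le R_0}w_{k+1}(x,y)\,dy.$$
Let $g(x_1,\dots,x_k)$ be Lipschitz and supported in $(B_R)^k$, and take $F=g$ in (3).

On the left side of (3), the first $k$ particles obey (2). The others have energy at least $E_N-Ck\rho$. Each interacting pair between the two groups contributes at least $-\|v_-\|_\infty$. Together with Hardy's inequality in each $x_i$, this gives

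$$\int g^2K_k+\sum_{i<j\le k}\int\frac{g^2w_k}{|x_i-x_j|^2}\le C\int\big(|\nabla g|^2w_k+g^2\mathcal E_k\big).\tag{11}$$

Next let $g\ge0$ be $C^{1,1}$. Testing the Euler–Lagrange equation with $g\Psi$ gives
$$\tfrac12\int(-\Delta g)\Psi^2+\int g\big(|\nabla\Psi|^2+(V-E_N)\Psi^2\big)=0.$$
Drop the kinetic energy of the first $k$ particles and treat the others as before. We get

$$\int(-\Delta g)\,w_k\le C\int g\Big(\mathcal E_k+\sum_{i<j\le k}1_{\{|x_i-x_j|\le R_0\}}w_k\Big).\tag{12}$$

**Step 3: Davies' estimate near a collision.** Let $\mathcal B_r\subset\mathbb R^{3k}$ be balls with a common centre, with $r\ge1$ and $\mathcal B_{4r}\subset(B_R)^k$. Put $t=|x_i-x_j|$. Let $\zeta$ equal $1$ on $\mathcal B_r$ and $0$ outside $\mathcal B_{2r}$, with $0\le\zeta\le1$ and $|\nabla\zeta|\le1/r$.

For $0<\kappa\le1$, the function $g=\zeta\max\{t,R_0\}^{-\kappa}$ satisfies $g\le1$ and
$$|\nabla g|^2\le4\kappa^2g^2t^{-2}+2r^{-2\kappa}(r^{-2}+t^{-2})1_{\mathcal B_{2r}}.$$
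Insert this in (11). For small $\kappa$, the first term is absorbed by the left side. To bound $\int_{\mathcal B_{2r}}t^{-2}w_k$, use (11) once more with a cutoff supported in $\mathcal B_{4r}$. The result is

$$\int_{\mathcal B_r}1_{\{t\le R_0\}}w_k\le Cr^{-2-2\kappa}\int_{\mathcal B_{4r}}w_k+C\int_{\mathcal B_{4r}}\mathcal E_k.\tag{13}$$

**Step 4: a mean value inequality.** Fix $0<\theta<\frac12$ and $\alpha'\in(\max\{\alpha,\theta\},\frac12)$. Let $b$ be a power of $2$ comparable to $\rho^{-\theta}$. Take a centre allowed in the definition of $S_k(\alpha)$, and let $A(r)$ be the average of $w_k$ over $\mathcal B_r$.

In (12), use the Newton potential $g$ defined by
$$-\Delta g=|\mathcal B_{r/2}|^{-1}1_{\mathcal B_{r/2}}-|\mathcal B_r|^{-1}1_{\mathcal B_r}.$$
It vanishes outside $\mathcal B_r$, and $0\le g\le Cr^{2-3k}$. With (13) we obtain, for $2\le r\le b$,
$$A(r/2)\le A(r)+C(r^{-2\kappa}+\rho r^2)A(4r)+Cr^2S_{k+1}(\alpha').$$

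Let $A^*(r)$ be the maximum of $A$ over the dyadic radii in $[r,4b]$. Then
$$A^*(r/2)\le\big(1+Cr^{-2\kappa}+C\rho r^2\big)A^*(r)+Cr^2S_{k+1}(\alpha').$$
The product of the prefactors over dyadic $r\in[2,b]$ is bounded.

By Hölder's inequality, translation invariance and (9), we have $A^*(b)\le Cq^k$, where $q=b^{-3}+\sqrt\rho/b$. Therefore

$$S_k(\alpha)\le Cq^k+Cb^2S_{k+1}(\alpha').\tag{14}$$

**Step 5: bootstrap.** Suppose that (10) holds with some $\beta\in(0,1)$, and take $\theta<\beta/2$. Iterate (14) $j$ times, using $b^2q\le2$:
$$S_k(\alpha)\le Cq^k+Cb^{2j}\rho^{\beta(k+j)}.$$
For large $j$ the last term is at most $Cq^k$. So (10) also holds with the exponent $\min\{3\theta,\frac12+\theta\}$.

For $0<\beta<1$ we have $\min\{3\beta/2,(1+\beta)/2\}>\beta$. Hence the supremum of the admissible exponents in (10) is at least $1$. ∎

## 5. Proof of Theorem 1(a)

The upper bound is in Lemma 6. For the lower bound, put
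$$w(y)=w_2(y,0),\qquad K(y)=N(N-1)\int|\nabla_1\Psi(y,0,\cdot)|^2.$$
Let $m(r)^2$, with $m\ge0$, be the mean of $w$ over the sphere $|y|=r$. By the Cauchy–Schwarz inequality, $|\nabla w|\le2\sqrt{wK}$ and

$$\int_{B_s}|\nabla m|^2\le\int_{B_s}K=L^{-3}\sum_i\int\nu_i(s)|\nabla_i\Psi|^2.\tag{15}$$

Let $1\le s\le\rho^{-2/5}$. Proposition 9 gives $\int_{B_s}w\lesssim s^3\rho^2$. Combined with (11), it also gives

$$\Theta(s):=L^{-3}\sum_i\int\nu_i(s)(\nu_i(s)-1)|\nabla_i\Psi|^2\le Cs^{-3}\int_{(B_{2s})^3}K_3\lesssim s^4\rho^3.\tag{16}$$

For integers $\nu\ge0$ and real $M\ge1$ we have $\nu\le M+\nu(\nu-1)/M$. Take $M=1+s^2\sqrt\rho$ and use (7) and (16). Then

$$\int_{B_s}K\lesssim\rho^2(1+s^2\sqrt\rho).\tag{17}$$

**A lower bound on the pair density.** Set $b=\rho^{-2/9}$ and $\ell=\rho^{-5/14}$. By (15) and (17), the oscillation of $m$ on $[s,2s]$ is $\lesssim\rho(s^{-1/2}+s^{1/2}\rho^{1/4})$. Summing over dyadic intervals gives
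$$\sup_{b\le s\le2\ell}|m(s)-m(b)|\lesssim\rho^{1+1/14}.$$

By Jensen's inequality for $n_{B_\ell}$,
$$(\rho|B_\ell|)^2-\rho|B_\ell|\le\iint_{B_\ell\times B_\ell}w(x-x')\,dx\,dx'\le|B_\ell|^2\sup_{[b,2\ell]}m^2+|B_\ell|\int_{B_b}w.$$
Here $(\rho\ell^3)^{-1}=\rho^{1/14}$ and $(b/\ell)^3\le\rho^{1/3}$. The last two displays therefore imply
$$m(b)^2\ge\rho^2(1-C\rho^{1/15}).$$

**The energy.** Let $T_{\rm far}=\sum_i\int1_{\{\nu_i(b)=0\}}|\nabla_i\Psi|^2$. For every integer $\nu\ge0$,
$$1\ge1_{\{\nu=0\}}+\nu-\nu(\nu-1).$$
The potential energy equals $\frac12L^3\int vm^2$ exactly. Hence (15), (4) and (16) give
$$\frac{E_N}{L^3}\ge\frac{T_{\rm far}}{L^3}+\int_{B_b}\Big(|\nabla m|^2+\tfrac12vm^2\Big)-\Theta(b)\ge\frac{T_{\rm far}}{L^3}+4\pi a\rho^2-C\rho^{2+1/15},$$
since $b^4\rho^3=\rho^{2+1/9}$. This proves the energy estimate. With Lemma 6, it also shows that $T_{\rm far}\le C\rho^{2+1/15}L^3$.

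**Condensation.** We argue as in [7]. By Section 2, an arbitrary ground state has the same values of $T$ and $T_{\rm far}$ as its averaged version $\Psi$.

Apply the Sobolev–Poincaré inequality $\|u-\bar u\|_2\le C\|\nabla u\|_{6/5}$ in each variable $x_i$. Then use Hölder's inequality separately on $\{\nu_i(b)=0\}$ and on its complement, which has volume at most $CNb^3$. The expected number of particles outside the constant orbital is at most
$$CL^2\big(T_{\rm far}+(\rho b^3)^{2/3}T[\Psi]\big)\le CN\rho^{16/15}L^2.\qquad∎$$

## 6. Proof of Theorem 2

We deform $v$ into a nonnegative potential while keeping $a$ fixed, and show that the energy changes by $o(\rho^{5/2})$ per unit volume. The key fact is that at short distances the pair density is nearly a multiple of $f^2$. This is a rigorous form of a relation familiar from Tan's theory of the contact [12].

Since $v$ is now bounded, $\Psi\in H^2$, and $f$ is $C^1$ and bounded away from zero.

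**Lemma 10.** There is a number $\mathcal C$ such that $\|m^2-\mathcal Cf^2\|_{W^{1,1}(B_{R_0})}\lesssim\rho^{23/9}$.

*Proof.* Keep $b=\rho^{-2/9}$. Separate the centre of mass $X$ of the first two particles, and define a function with values in $L^2(\Lambda^{N-1})$ by
$$\varphi(y)=\sqrt{N(N-1)L^{-3}}\ \Psi(X+y/2,\,X-y/2,\,x_3,\dots,x_N).$$
Then $\|\varphi(y)\|^2=w(y)$. By Lemma 6, there is $C_1$ such that
$$\mathcal A=-\tfrac12\Delta_X+H_{N-2}-E_N+C_1\rho\ge0.$$

Let $V'$ be the interaction of the first two particles with the rest. The Schrödinger equation reads
$$(-2\Delta_y+v+\mathcal A)\varphi=\mathcal S,\qquad\mathcal S=(C_1\rho-V')\varphi.$$
Here $|V'|$ is at most a constant times the number of other particles within $R_0$ of the pair. Proposition 9 with $k=2,3,4$ therefore gives

$$\int_{B_s}\big(\|\mathcal S\|^2+|(\varphi,\mathcal S)|\big)\lesssim s^3\rho^3,\qquad1\le s\le2b.\tag{18}$$

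Put $\psi=\varphi/f$, $h=\|\psi\|^2=w/f^2$, and
$$d(\psi)=2\|\nabla\psi\|^2+(\psi,\mathcal A\psi),\qquad D(s)=\int_{B_s}d(\psi).$$
The scattering equation for $f$ gives

$$-2\operatorname{div}(f^2\nabla\psi)+f^2\mathcal A\psi=f\mathcal S,\qquad\operatorname{div}(f^2\nabla h)=f^2d(\psi)-(\varphi,\mathcal S).\tag{19}$$

**The scale $b$.** Test the second equation in (19) with a cutoff between $B_b$ and $B_{2b}$. On that annulus, $|\nabla h|\le C(\sqrt{wK}+b^{-2}w)$. Using $\int_{B_{2b}}w\lesssim b^3\rho^2$, (17) and (18), we find

$$D(b)\lesssim b^{1/2}\rho^2+b^3\rho^3.\tag{20}$$

**Smaller scales.** We use a Campanato iteration. For $1\le s\le b$, let $u$ minimize $\int_{B_s}d(u)$ with the boundary values of $\psi$. Then $\int_{B_s}d(u)\le D(s)$.

In an eigenbasis of $\mathcal A$, each component of $u$ and of $\nabla u$ solves $2\Delta g=\lambda g$ with $\lambda\ge0$. So $d(u)$ is subharmonic, and its spherical means increase with the radius. Consequently, for $0<\theta<1$,
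$$\int_{B_{\theta s}}d(u)\le\theta^3D(s),\qquad\int_{B_s}|y|^{-2}d(u)\le3s^{-2}D(s).$$

Let $\xi=\psi-u$. Testing the equations for $\psi$ and $u$ with $\xi$ gives
$$\int_{B_s}f^2d(\xi)=\int_{B_s}f\,(\mathcal S,\xi)-\int_{B_s}(f^2-1)\big(2(\nabla u,\nabla\xi)+(u,\mathcal A\xi)\big).$$
Since $|f^2-1|\le C/|y|$, the Poincaré and Cauchy–Schwarz inequalities yield
$$\int_{B_s}d(\xi)\le Cs^{-2}D(s)+Cs^2\int_{B_s}\|\mathcal S\|^2.$$
Thus, by (18),
$$D(\theta s)\le(2\theta^3+Cs^{-2})D(s)+C_\varepsilon s^5\rho^{3-\varepsilon}.$$

Given $\varepsilon>0$, choose $\theta$ with $3\theta^\varepsilon\le1$. Then choose $s_0\ge R_0/\theta$ with $Cs_0^{-2}\le\theta^3$. For $s_0\le s\le b$, the function $Y(s)=s^{\varepsilon-3}D(s)$ satisfies
$$Y(\theta s)\le Y(s)+C_\varepsilon s^{2+\varepsilon}\rho^{3-\varepsilon}.$$
Iterate from $s=b$ until the radius falls below $s_0$. With (20), we obtain
$$D(R_0)\lesssim b^{-3}D(b)+b^2\rho^3\lesssim b^{-5/2}\rho^2+b^2\rho^3=2\rho^{23/9}.$$

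**Conclusion.** The spherical mean of $h$ is $\bar h=m^2/f^2$. Integrating the second equation in (19) over $B_r$ gives $r^2|\bar h'(r)|\lesssim\rho^{23/9}$ for $r\le R_0$. The lemma follows with $\mathcal C=\bar h(R_0)$. ∎

**The deformation.** For $0\le t\le1$, let $u_t=v+tv_-$, with scattering length $a_t\in[a,R_0]$. The radial scattering equation is a linear ODE, so $a_t$ is smooth in $t$. Put
$$\sigma_t=a/a_t,\qquad v_t(x)=\sigma_t^{-2}u_t(x/\sigma_t).$$
Then $v_0=v$ and $v_1\ge0$. Every $v_t$ has scattering length $a$ and range at most $R_0$.

By (2) and (5), $H_N(u_t)\ge c(T+W_{R_0/a})$. After dilation, $v_t$ satisfies (2) with a constant independent of $t$. The potentials $v_t$ are uniformly bounded. So are their scattering solutions $f_t$, together with $\nabla f_t$ and $1/f_t$. Hence all the preceding estimates hold uniformly in $t$.

For $p\in W^{1,1}(B_{R_0})$, the function
$$t\mapsto\int v_t\,p=\sigma_t\int u_t(y)\,p(\sigma_ty)\,dy$$
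is differentiable. Its derivative $\mathcal L_t(p)$ satisfies $|\mathcal L_t(p)|\le C\|p\|_{W^{1,1}}$.

By (1), the function $s\mapsto\int2|\nabla f_t|^2+v_sf_t^2$ attains its minimum $8\pi a$ at $s=t$. So $\mathcal L_t(f_t^2)=0$ for $0<t<1$.

Let $m_t$ be the function $m$ for the potential $v_t$. The variational principle gives
$$E_N(v_s)\le E_N(v_t)+\tfrac12L^3\int(v_s-v_t)\,m_t^2.$$
By (15) and (17), $m_t^2$ is bounded in $W^{1,1}(B_{R_0})$ uniformly in $t$. Thus $t\mapsto E_N(v_t)$ is Lipschitz. For almost every $t$, Lemma 10 gives
$$L^{-3}\Big|\frac d{dt}E_N(v_t)\Big|=\tfrac12\big|\mathcal L_t(m_t^2-\mathcal C_tf_t^2)\big|\lesssim\rho^{23/9}.$$
Hence $|E_N(v)-E_N(v_1)|\lesssim\rho^{23/9}L^3$, and $23/9>5/2$.

For a bounded, nonnegative, radial potential of finite range, the thermodynamic energy density exists and does not depend on the boundary conditions. It satisfies the formula of Theorem 2: the lower bound is in [3, Part II], and the upper bound is [5, Theorem 1.1]. Applying this to $v_1$ completes the proof. ∎

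## 7. Proof of Theorem 1(b)

Let $v^r=v1_{\{|x|\le r\}}$ and $v^\infty=v$, with Hamiltonians $H^r$ and torus ground state energies $E^r$. Decompose the tail dyadically and use (5). For large $r$ and all $r'\in[r,\infty]$,

$$\pm(H^{r'}-H^r)\le Cr^{-\gamma}(T+W),\tag{21}$$

both in $\mathbb R^3$ and on $\Lambda$. In particular, $v^r$ satisfies (2) with constant $c_0/2$ for large $r$.

By this uniform coercivity, the minimizers of (1) for $v^r$ have uniformly bounded $\|\nabla f\|_2$. Since $v-v^r\to0$ in $L^1\cap L^{3/2}$, the Sobolev inequality gives $a(v^r)\to a$.

Apply Proposition 7 to $v^r$ with $R=L/10$. The weight is then at least $e^{-9}$, and $E^r\ge0$ for small $\rho$ by part (a). Therefore
$$H^r\ge c'(T+W)-C_r\rho^2L^3,$$
with $c'>0$ independent of $r$.

Fix $r_1$ so large that the coefficient in (21) is at most $c'/2$. For all $r\in[r_1,\infty]$ we then have
$$H^r\ge\tfrac{c'}2(T+W)-C\rho^2L^3.$$
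We also have $E^r\le C\rho^2L^3$. This follows from (7) and (21), using the ground state of $H^{r_1}$ as a trial function.

So the ground states of all these $H^r$ satisfy (7) with one constant. By (21), $|E^\infty-E^r|\le Cr^{-\gamma}\rho^2L^3$. Apply part (a) to $v^r$, let $\rho\to0$, and then let $r\to\infty$. ∎

## 8. Proof of Theorem 3

We construct clusters of bounded diameter whose energy is always positive, but whose energy per particle tends to zero.

Let $\lambda_0=4\pi^2$ be the lowest Dirichlet eigenvalue of $B_{1/2}$. Let $u=c\sin(2\pi|x|)/|x|$ be its normalized eigenfunction, and put $\mu=u^2$. A *cluster function* is an $H^1$ function of $n$ particles supported where all mutual distances are at most $1$. The lower bounds in Steps 1 and 3 hold both in $\mathbb R^3$ and on tori with $L\ge10$.

**Step 1: kinetic energy of clusters.** Let $\Phi$ be a cluster function and $0<\varepsilon<\frac14$. Fix all particles except $x_i$, and let $d_i$ be the distance from $x_i$ to them.

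The set $\{d_i<2\varepsilon\}$ has diameter at most $1+4\varepsilon$. By the isodiametric and Faber–Krahn inequalities, its lowest Dirichlet eigenvalue is at least $\lambda_0(1+4\varepsilon)^{-2}$. An IMS localization between $d_i=\varepsilon$ and $d_i=2\varepsilon$ gives
$$\int|\nabla_i\Phi|^2\ge\lambda_0(1+4\varepsilon)^{-2}\int|\Phi|^2-C_\varepsilon\int_{\{d_i>\varepsilon\}}|\Phi|^2.$$

At most $C\varepsilon^{-3}$ particles of a cluster have $d_i>\varepsilon$. Hence $T\ge n\lambda_0(1+4\varepsilon)^{-2}-C'_\varepsilon$. We can therefore choose $n_1<n_2<\cdots$ such that, on cluster functions,

$$T\ge n\lambda_0(1-2^{-j-1})\quad\text{whenever }n\ge n_j.\tag{22}$$

**Step 2: the potential.** The Fourier transform of $\mu$ is radial. It equals a positive constant times
$$k^{-1}\int_0^{1/2}\frac{\sin^2(2\pi r)}r\,\sin(kr)\,dr=16\pi^2k^{-4}\cos(k/2)+O(k^{-5}),$$
by repeated integration by parts. So it has arbitrarily large zeros. Choose zeros $k_j\ge16\lambda_0n_j$, and define
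$$s_j(x)=\frac{\sin(k_j|x|)}{k_j|x|},\qquad p=\lambda_0\sum_{j\ge1}2^{1-j}s_j,\qquad v(x)=\begin{cases}p(x),&|x|\le1,\\+\infty,&1<|x|\le3,\\0,&|x|>3.\end{cases}$$

Each $s_j$ is the average of $e^{ik_j\omega\cdot x}$ over $\omega\in S^2$, so it is positive definite. The function $p$ is continuous, and
$$p(0)=2\lambda_0,\qquad p*\mu=0,\qquad|\nabla p(x)|\le C/|x|.$$

**Step 3: there is no binding.** Consider a cluster of $n$ particles, and let $J=\#\{j:n_j\le n\}$.

Positive definiteness gives $\sum_{i<l}s_j(x_i-x_l)\ge-n/2$. By (22), the terms with $j\le J$ contribute at least
$$-n\lambda_0(1-2^{-J})\ge-(1-2^{-J-1})T.$$

For $j>J$, use $|s_j(x)|\le k_j^{-1}|x|^{-2}$ on $B_1$, together with Hardy's inequality $\sum_{i<l}|x_i-x_l|^{-2}\le2nT$. Since $n<n_j$, these terms contribute at least
$$-\sum_{j>J}2^{-j-2}\,T=-2^{-J-2}T.$$
Thus $H_n\ge2^{-J-2}T$ on cluster functions.

A function of finite energy vanishes wherever some distance lies in $(1,3]$. On the remaining configurations, the relation $|x_i-x_l|\le1$ is an equivalence relation, and different classes do not interact. The sets of configurations belonging to different partitions are a positive distance apart. We may therefore treat each partition separately and apply the cluster bound to each class.

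This proves $H_N\ge c_NT$ with $c_N>0$, and also $e(\rho)\ge0$. In (1), the case $n=2$ shows that the region $|x|\le1$ contributes a nonnegative amount. What remains is the hard sphere problem of radius $3$. Hence $a=3$.

**Step 4: large clusters have small energy per particle.** Let $x_1,\dots,x_n$ be independent with law $\mu$, and put
$$Y=\frac1n\sum_{i,l=1}^np(x_i-x_l)=\Big\|n^{-1/2}\sum_i\xi(x_i)\Big\|^2.$$
Here $\xi(x)=\big((2^{1-j}\lambda_0)^{1/2}e^{ik_j\omega\cdot x}\big)_{j,\omega}$ lies in $L^2(\mathbb N\times S^2)$, with normalized measure on $S^2$.

The random vectors $\xi(x_i)$ are bounded, and they have mean zero because $\hat\mu(k_j)=0$. By the central limit theorem in Hilbert space, $n^{-1/2}\sum_i\xi(x_i)$ converges in law to a centred Gaussian. Such a Gaussian gives positive mass to every ball about the origin. Hence, for each $\delta>0$, the function $F=(\delta-Y)_+$ satisfies $\liminf_n\mathbb EF^2>0$.

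Next, $\nabla_iY=\frac2n\sum_{l\ne i}\nabla p(x_i-x_l)$. Given $x_i$, the summands are independent. They have mean $\nabla(p*\mu)=0$ and uniformly bounded variance, since $|x|^{-2}$ is locally integrable. So $\mathbb E|\nabla F|^2\le C$, uniformly in $n$.

The cluster function $\Phi=Fu^{\otimes n}$ has kinetic energy $n\lambda_0\,\mathbb EF^2+\mathbb E|\nabla F|^2$. On its support,
$$V=\tfrac n2(Y-2\lambda_0)\le\tfrac{n\delta}2-n\lambda_0.$$
Therefore $H_n[\Phi]/\|\Phi\|^2\le n\delta/2+C_\delta$ for large $n$.

Fix $\rho$, and take $n>1000\rho$ large. Place $\lfloor N/n\rfloor$ translates of this cluster in $\Lambda$, with centres at least $5$ apart. Put the remaining particles into one further ball, at a cost independent of $L$. The clusters do not interact, so
$$e(\rho)\le\rho\,(\delta/2+C_\delta/n).$$
Let $n\to\infty$ and then $\delta\to0$. ∎

## 9. Proof of Corollary 4

Let $H(\lambda)$ be the Hamiltonian with potential $v_+-\lambda v_-$. Inequality (5), rescaled to unit length $\delta$, gives $H(0)\ge c(T+W)$. By (5) and the decay of $v$, we also have $\sum_{i<j}v_-(x_i-x_j)\le C(T+W)$.

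The set of non-binding $\lambda\ge0$ is closed and convex, and by these two bounds it contains all small $\lambda$. This defines $\lambda_c>0$.

If $\lambda<\lambda'\le\lambda_c$ with $\lambda'$ finite, then
$$H(\lambda)=\Big(1-\frac\lambda{\lambda'}\Big)H(0)+\frac\lambda{\lambda'}H(\lambda')\ge c\Big(1-\frac\lambda{\lambda'}\Big)(T+W).$$
So Theorem 1 applies whenever the scattering length is positive, which is the conjectured statement.

Finally, the potential of Theorem 3 is bounded below by a positive constant near the origin. It is non-binding, has $a>0$, and violates the formula. For this potential, $\lambda_c=1$ and the conjecture fails at $\lambda_c$. ∎
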